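\documentclass[pra,onecolumn,aps,amssymb,amsmath]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rd}{{\rm d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Depolarization of the Coulomb quantum Hall ferromagnet by a single charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ electrons with spin and Coulomb repulsion in the lowest Landau level on the sphere, with no Zeeman energy. At filling factor one the ground state is a saturated ferromagnet. We prove that adding or removing one electron brings the total spin down to $O(N^{9/10})$, so that the polarization jumps from one to zero in the limit of large $N$. In an appendix, we deduce that the spin correlations converge to those of the skyrmion predicted by Sondhi, Karlhede, Kivelson and Rezayi. We do not prove that the spin is exactly minimal, as it is in numerical simulations.
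\end{abstract}

\maketitle

\section{Introduction and main result}

A striking feature of the quantum Hall ferromagnet is its sensitivity to the number of electrons. When there are as many electrons as orbitals in the lowest Landau level, the Coulomb repulsion aligns all the spins, even without a Zeeman term. Exact diagonalization on the sphere indicates that one electron more, or one less, destroys the whole magnetization~\cite{Rezayi}. Our purpose is to prove this for large systems, starting from the many-body Hamiltonian.

We work on Haldane's sphere~\cite{Haldane}, which carries $2j$ flux quanta and has radius $R=\sqrt j$ in units of the magnetic length. The lowest Landau level $\gh$ is the spin-$j$ representation of $SU(2)$ and has dimension $n=2j+1$. The Hamiltonian on $\bigwedge^N(\gh\otimes\mathbb C^2)$ is
\begin{equation}
H=\mathcal P\sum_{1\le i<i'\le N}\frac1{R\,|\omega_i-\omega_{i'}|}\;\mathcal P,
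\qquad N=n+Q,\quad Q=\pm1,
\label{eq:H}
\end{equation}
where $\omega_i\in\mathbb S^2$ and $\mathcal P$ projects every electron on $\gh$. It commutes with the total spin $\mathbf S=\sum_i\bs_i$ and with the total orbital angular momentum $\mathbf L=\sum_i\bl_i$. We define $S,L\ge0$ by $\mathbf S^2=S(S+1)$ and $\mathbf L^2=L(L+1)$.

The collapse of $S$ was discovered by Rezayi~\cite{Rezayi} and confirmed in~\cite{XieHe,KWJ}. The accepted explanation is due to Sondhi, Karlhede, Kivelson and Rezayi~\cite{SKKR}, following Lee and Kane~\cite{LeeKane}. They replaced $H$ by a classical non-linear sigma model, in which the extra charge is carried by a spin texture of degree $\pm1$, called a skyrmion. The Coulomb repulsion should spread this texture evenly over the sphere, and its average spin then vanishes. This picture is supported by Hartree-Fock theory~\cite{FBCM,Moon} and by Knight shift measurements~\cite{Barrett}.

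Exact results are available for the contact interaction, whose lowest states were classified by MacDonald, Fertig and Brey~\cite{MFB} (see~\cite{GaoKhalaf} for a recent extension to Chern bands). In that model, however, all the values of $S$ have the same energy. For the Coulomb interaction they are expected to be separated, on a macroscopic scale of spin, by energies of order $1/R\sim N^{-1/2}$ only. The question therefore calls for a lower bound on $H$ with an error $o(N^{-1/2})$ in the \emph{total} energy. Rigorous lower bounds for Coulomb systems in a Landau level have recently been obtained by semidefinite programming~\cite{GaoWang}, but they concern the energy per particle of polarized electrons. We are not aware of an earlier proof that the polarization $2S/N$ of the ground state of~\eqref{eq:H} stays away from one.

To state our result, we note that $\gh\otimes\mathbb C^2$ is the sum of two multiplets of $\bl+\bs$, of dimensions $n\pm1$. Let $\Omega$ be the Slater determinant which fills the multiplet of dimension $N$, and let $E_\Omega=\av{\Omega,H\Omega}$. This is the spherical version of the skyrmion trial state of~\cite{Moon}.

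\begin{theorem}[Depolarization by one charge]\label{thm:main}
There are universal constants $c,C>0$ such that, for all $n\ge3$ and $N=n\pm1$,
\begin{equation}
H\ \ge\ E_\Omega+\frac{c}{\sqrt N}\left\{\Big(\frac SN\Big)^{5/2}+\Big(\frac LN\Big)^{2}\right\}-\frac{C}{N^{3/4}}.
\label{eq:main}
\end{equation}
In particular, every ground state multiplet of $H$ has
\begin{equation}
S=O(N^{9/10}),\qquad L=O(N^{7/8}).
\end{equation}
\end{theorem}

A small total spin could also result from spin disorder. Our second statement rules this out, and identifies the order which replaces ferromagnetism.

\begin{theorem}[Skyrmion correlations]\label{thm:corr}
Let $\Psi_N$ be normalized states with $\av{\Psi_N,H\Psi_N}\le E_\Omega+o(N^{-1/2})$, for instance ground states. Then, for every continuous function $f$ on $[-1,1]$,
\begin{equation}
\lim_{N\to\infty}\frac{4}{N^2}\Big\langle\Psi_N,\sum_{i\ne i'}f(\omega_i\cdot\omega_{i'})\,\bs_i\cdot\bs_{i'}\,\Psi_N\Big\rangle=\frac12\int_{-1}^1u\,f(u)\,\rd u .
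\label{eq:corr}
\end{equation}
\end{theorem}

Thus two spins located at $\omega$ and $\omega'$ have the correlation $\omega\cdot\omega'/4$. This is the value for a texture of full local polarization which points in the direction $\pm\omega$, up to a global rotation.

We emphasize that the simulations suggest more than we prove, namely that $S=L=0$ when $N$ is even. Our estimates do not resolve the individual multiplets, and we do not believe that the exponents $9/10$ and $7/8$ have any significance. On the other hand, the results apply to all states of sufficiently low energy. Since $\av{\Omega,S_z\Omega}=0$, the polarization still tends to zero and~\eqref{eq:corr} still holds in the presence of a Zeeman energy $o(N^{-3/2})$ per spin.

The proof splits the Coulomb interaction at an adjustable length. The long-range part is an interaction between smeared charges and is positive definite, as in Onsager's lemma~\cite{Onsager} and its use in~\cite{LiebNarnhofer,LiebOxford}. It forces the extra charge to be almost uniform. The short-range part is written in terms of the charges contained in spherical caps, in the spirit of the Fefferman-de la Llave formula~\cite{FdlL}. These charges are integers, a fact which we use as in Yamada's inequality~\cite{Yamada}. Rotation averages of positive operators supported on a polar cap also underlie the bounds in~\cite{GaoWang} and in the works on the Laughlin gap quoted there. Here we find such a representation explicitly. It controls the correlation between the spin and the charge of a cap, and when the charge is uniform this correlation is a multiple of the total spin.

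We prove Theorem~\ref{thm:main} in the next section and Theorem~\ref{thm:corr} in Appendix~\ref{app:skyrmion}.

\section{Proof of the inequality}

The letters $c,C$ denote positive universal constants, and $a\asymp b$ means $cb\le a\le Cb$. By increasing $C$ in~\eqref{eq:main}, we may assume that $n$ is large. The measure $\rd\omega$ on $\mathbb S^2$ has total mass one. We set
$$b_i=4^{-i}\binom{2i}{i}\asymp(i+1)^{-1/2}\qquad(i=0,1,2,\dots),$$
and $b_i=0$ for all other real $i$. Then $2i\,b_i=(2i-1)\,b_{i-1}$.

A rotation-invariant operator $U$ on $\gh\otimes\gh$ is equal to a number $U_J$ on each subspace of pair angular momentum $J=0,\dots,n-1$. We call $J$ \emph{symmetric} if $n-1-J$ is even and \emph{antisymmetric} otherwise, according to the behavior of this subspace under the exchange of the two factors. We write $H[U]=\sum_{i\ne i'}U_{ii'}$. The Coulomb pseudopotentials were computed in~\cite{FOC}. In our notation, the result is that $H=H[V]$ with
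\begin{equation}
V_J=\lambda\,b_{n-1-J}\,b_{n+J},\qquad \lambda=\frac1{4Rb_n^2}\asymp\sqrt n .
\label{eq:V}
\end{equation}

Let $|k\rangle$, $0\le k<n$, be the basis of $\gh$ with $\ell_z|k\rangle=(j-k)|k\rangle$. If $X=\sum_kX_k|k\rangle\langle k|$, we denote by $X^\omega$ its image under a rotation which takes the north pole to $\omega$, and we set
$$\{X\otimes Y\}=\int X^\omega\otimes Y^\omega\,\rd\omega .$$
The number $\{X\otimes Y\}_J$ is the normalized trace of $X\otimes Y$ on the subspace $J$. It is therefore symmetric in $X$ and $Y$.

Let $N_{k\uparrow},N_{k\downarrow}$ be the occupation numbers of the $k$th rotated orbital, the spin axis being kept fixed. We introduce the charges
$$a_k=Q\,(N_{k\uparrow}+N_{k\downarrow}-1),\qquad A(X)=\sum_kX_ka_k,\qquad A_m=A(\Pi_m),\qquad \Pi_m=\sum_{k<m}|k\rangle\langle k| .$$
They depend on $\omega$, and they commute with each other when $\omega$ is fixed. The $a_k$ take the values $0,\pm1$, and $A_n=1$. By Schur's lemma $\int X^\omega\rd\omega=\tr X/n$, whence
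\begin{equation}
\int A(X)\,\rd\omega=\frac{\tr X}{n},\qquad \int A(X)A(Y)\,\rd\omega=H[\{X\otimes Y\}]+\text{constant}.
\label{eq:Schur}
\end{equation}

The law of these charges in the state $\Omega$ is very simple. For $Q=1$, the occupied orbitals are combinations of $|m-1,\downarrow\rangle$ and $|m,\uparrow\rangle$ with probabilities $m/n$ and $1-m/n$, where $0\le m\le n$. For $Q=-1$ the two probabilities are exchanged and $1\le m\le n-1$. Only the $m$th orbital straddles the boundary of $\Pi_m$. Hence, in both cases,
\begin{equation}
\text{in the state $\Omega$, the $A_m$ are independent, with values in $\{0,1\}$ and mean $m/n$.}
\label{eq:Bernoulli}
\end{equation}
This holds for every $\omega$, because $\Omega$ is invariant under joint rotations of space and spin.

We now write $V$ as an interaction between smeared charges. Inserting $b_i=\pi^{-1}\int_0^\infty e^{-(i+1/2)s}(1-e^{-s})^{-1/2}\rd s$ twice in~\eqref{eq:V}, we find
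\begin{equation}
V_J=\int_0^\infty\cosh\big((J+\tfrac12)\sigma\big)\,\nu(\sigma)\,\rd\sigma,\qquad
\nu(\sigma)=e^{-n\sigma}I(\sigma),\qquad
I(\sigma)=\frac{2\lambda}{\pi^2}\int_0^\infty\frac{e^{-2ns}\,\rd s}{\sqrt{(1-e^{-s})(1-e^{-s-\sigma})}} .
\label{eq:nu}
\end{equation}
We have $I(\sigma)\le C(1+\sigma^{-1/2})$ and $0\le-I'(\sigma)\le C\sigma^{-3/2}$ for all $\sigma>0$, as well as $I(\sigma)\ge c\,\sigma^{-1/2}$ for $\sigma\ge1/n$. Let $X_\tau=\sum_ke^{-\tau k}|k\rangle\langle k|$ and $x_\tau=\tr X_\tau/n$. The character formula gives
$$\{X_\tau\otimes X_\tau\}_J=e^{-(n-1)\tau}\,\frac{\sinh((J+\frac12)\tau)}{(2J+1)\sinh(\tau/2)} .$$
An integration by parts in~\eqref{eq:nu} therefore yields
\begin{equation}
V=\int_0^\infty\{X_\tau\otimes X_\tau\}\,g(\tau)\,\rd\tau,\qquad g(\tau)=2e^{-\tau}\sinh(\tau/2)\,\big(nI(\tau)-I'(\tau)\big)>0 .
\end{equation}
From the bounds on $I$ we obtain $g\le C(n\tau^{1/2}+\tau^{-1/2})$ for $\tau\le1$, and $g\le Cne^{-\tau/2}$ for $\tau\ge1$. Since $x_\tau\le\min\{1,(1+1/\tau)/n\}$, it follows that
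\begin{equation}
g(\tau)\,x_\tau^2\le\frac{C}{n\tau^{3/2}}\quad(\tau>0),\qquad\text{whereas}\qquad g(\tau)\asymp n\sqrt\tau,\quad x_\tau\asymp\frac1{n\tau}\quad(1/n\le\tau\le1).
\label{eq:g}
\end{equation}

For $0<t\le1$, the short-range part of the interaction is defined by
$$V^t=\int_t^\infty\{X_\tau\otimes X_\tau\}\,g(\tau)\,\rd\tau .$$
We expand it in terms of the cap interactions $U^{2m}=\{\Pi_m\otimes\Pi_m\}$ and $U^{2m+1}=\{\Pi_m\otimes\Pi_{m+1}\}$.

\begin{lemma}[Decomposition into caps]\label{lem:caps}
For $0<t\le1$ we have
\begin{equation}
V^t=V_0^t+\sum_{p=2}^nh^t_p\,U^p\qquad\text{with}\qquad h_p^t\ge0,
\label{eq:decomp}
\end{equation}
where $V^t_0\ge0$ is the value of $V^t$ at $J=0$. There is a universal $\delta\in(0,1]$ such that
\begin{equation}
h_p^t\ge c\,n\,p^{-5/2}\quad\text{if }p\le\delta/t,\qquad\qquad
\sum_{q\le p<2q}h_p^t\le C\,n\,q^{-3/2}e^{-qt/8}\quad\text{for }q=2,\dots,n .
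\label{eq:h}
\end{equation}
\end{lemma}

We postpone the proof to the end of the section. By~\eqref{eq:Schur} and~\eqref{eq:decomp},
\begin{equation}
H=\text{constant}+\sum_{p=2}^nh_p^t\,T_p+\int_0^tF_\tau\,g(\tau)\,\rd\tau,
\label{eq:SOS}
\end{equation}
where
$$T_{2m}=\int A_m(A_m-1)\,\rd\omega,\qquad T_{2m+1}=\int A_mA_{m+1}\,\rd\omega,\qquad F_\tau=\int\big(A(X_\tau)-x_\tau\big)^2\rd\omega .$$
All these operators are non-negative, because $A_m$ and $A_{m+1}$ are integers which differ by at most one.

We determine the constant by evaluating~\eqref{eq:SOS} in $\Omega$. By~\eqref{eq:Bernoulli} we have $\av{T_{2m}}_\Omega=0$ and $\av{T_{2m+1}}_\Omega=m(m+1)/n^2$. In both cases $\av{T_p}_\Omega\le n^{-2}\tr U^p$, so that
$$\sum_ph_p^t\av{T_p}_\Omega\le n^{-2}\tr V^t=\int_t^\infty x_\tau^2\,g(\tau)\,\rd\tau\le\frac{C}{n\sqrt t}.$$
A summation by parts and~\eqref{eq:Bernoulli} also give
$$\av{F_\tau}_\Omega\le(1-e^{-\tau})^2\sum_{m\ge1}e^{-2\tau(m-1)}\frac mn\le\frac1n,\qquad \int_0^t\av{F_\tau}_\Omega\,g(\tau)\,\rd\tau\le C\Big(t^{3/2}+\frac{\sqrt t}{n}\Big).$$
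From now on $\av{\cdot}$ is the expectation in an arbitrary normalized state. We have shown that, for $0<t\le1$,
\begin{equation}
\sum_{p=2}^nh_p^t\av{T_p}+\int_0^t\av{F_\tau}\,g(\tau)\,\rd\tau\le\av H-E_\Omega+C_1\Big(t^{3/2}+\frac1{n\sqrt t}\Big).
\label{eq:start}
\end{equation}
We set $\varepsilon=\av H-E_\Omega+(2C_1+1)\,n^{-3/4}$. The choice $t=n^{-1/2}$ gives
\begin{equation}
\varepsilon\ge n^{-3/4},\qquad \int_0^{n^{-1/2}}\av{F_\tau}\,g(\tau)\,\rd\tau\le\varepsilon .
\label{eq:F}
\end{equation}
The choice $t=\delta/q$ and the first bound in~\eqref{eq:h} give, for every $q\ge1$,
\begin{equation}
\Theta(q):=\sum_{2\le p\le\min(q,n)}\av{T_p}\le C\Big(\frac qn+\frac{q^3}{n^2}+\frac{\varepsilon\,q^{5/2}}{n}\Big).
\label{eq:Theta}
\end{equation}
It remains to estimate $L$ and $S$ by means of~\eqref{eq:F} and~\eqref{eq:Theta}.

\subsection{Bound on $L$ in terms of $\varepsilon$}

The vector operator $\int\omega\,X_\tau^\omega\,\rd\omega$ on $\gh$ is a multiple $\gamma_\tau\bl$ of $\bl$. Taking the trace against $\bl$, we find for $1/n\le\tau\le2/n$
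$$\gamma_\tau=\frac{\tr(X_\tau\ell_z)}{3\tr\ell_z^2}=e^{-\tau j}\,\frac{\tr(\ell_z\sinh\tau\ell_z)}{3\tr\ell_z^2}\ge\frac1{3en}.$$
Since $\int\omega\,(A(X_\tau)-x_\tau)\,\rd\omega=Q\gamma_\tau\mathbf L$, Bessel's inequality gives $\av{F_\tau}\ge3\gamma_\tau^2\av{\mathbf L^2}$. We integrate over $[1/n,2/n]$ and use~\eqref{eq:g} and~\eqref{eq:F} to obtain
\begin{equation}
\varepsilon\ge c\,n^{-5/2}\av{\mathbf L^2}.
\label{eq:L}
\end{equation}

\subsection{Bound on $S$ in terms of $\varepsilon$}

Let $\varsigma_k=(N_{k\uparrow}-N_{k\downarrow})/2$ be the spin of the $k$th rotated orbital, and $\Sigma(X)=\sum_kX_k\varsigma_k$. An orbital with a non-zero spin is singly occupied and hence neutral, in which case $A_{k+1}=A_k$. Since $|A_k|\le A_k^2$, we deduce that
\begin{equation}
\varsigma_k\,A_{k+1}=\varsigma_k\,A_k,\qquad |\varsigma_kA_k|\le\tfrac12A_kA_{k+1}.
\label{eq:key}
\end{equation}
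This is our link between the spin and the energy. In order to use it, we introduce the linear map
$$K[U]=Q\Big(\sum_{i\ne i'}s_i^z\,U_{ii'}+\frac{S_z}{n}\tr\big((\mathsf X-1)U\big)\Big),$$
where $\mathsf X$ exchanges the two factors of $\gh\otimes\gh$. The same computation as for~\eqref{eq:Schur} shows that
$$K[\{X\otimes Y\}]=\int\Sigma(X)A(Y)\,\rd\omega,\qquad K[1]=S_z .$$
By the symmetry of $\{X\otimes Y\}$ and the first relation in~\eqref{eq:key},
$$K[U^{2k+1}-U^{2k}]=K[U^{2k+2}-U^{2k+1}]=\int\varsigma_kA_k\,\rd\omega .$$
As $U^0=0$ and $A_0=0$, the second relation in~\eqref{eq:key} gives $|\av{K[U^p]}|\le\Theta(p)$. We insert this in~\eqref{eq:decomp} and sum over dyadic blocks, using~\eqref{eq:h} and~\eqref{eq:Theta}. The result is
\begin{equation}
\big|\av{K[V^t]}-V_0^t\av{S_z}\big|\le C\sum_{q=2,4,8,\dots}n\,q^{-3/2}e^{-qt/8}\,\Theta(2q)\le C\Big(1+\frac1{n\,t^{3/2}}+\frac\varepsilon t\Big).
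\label{eq:K}
\end{equation}

We now subtract the two quantities corresponding to $t$ and $2t$. Since $\int\Sigma(X_\tau)\,\rd\omega=x_\tau S_z$, we have
\begin{multline}
\av{K[V^t-V^{2t}]}-(V_0^t-V_0^{2t})\av{S_z}
=\av{S_z}\int_t^{2t}\big(x_\tau^2-e^{-(n-1)\tau}\big)g(\tau)\,\rd\tau\\
+\int_t^{2t}\!\!\int\big\langle\Sigma(X_\tau)\big(A(X_\tau)-x_\tau\big)\big\rangle\,\rd\omega\;g(\tau)\,\rd\tau .
\label{eq:diff}
\end{multline}
Assume that $C_2/n\le t\le n^{-1/2}/2$. If the constant $C_2$ is large enough, then~\eqref{eq:g} shows that the coefficient of $\av{S_z}$ on the right side is at least $c/(n\sqrt t)$. In the last term we use $\|\Sigma(X_\tau)\|\le nx_\tau/2$. By Schwarz's inequality, \eqref{eq:g} and~\eqref{eq:F}, its modulus is at most $C(n\,t^{-1/2}\varepsilon)^{1/2}$. Comparing with~\eqref{eq:K}, we arrive at
$$\frac{|\av{S_z}|}{n}\le C\Big(\sqrt t+\frac1{nt}+\frac{\xi}{\sqrt{nt}}+\xi^{1/2}(nt)^{1/4}\Big),\qquad \xi:=\varepsilon\sqrt n\ge n^{-1/4}.$$
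If $\xi\le1$ we choose $nt=C_2\,\xi^{-2/5}$. Then $t\le C_2n^{-9/10}$, which is allowed for large $n$, and each of the four terms is at most $C\xi^{2/5}$. If $\xi>1$ the bound $|\av{S_z}|/n\le C\xi^{2/5}$ is trivial. In all cases,
\begin{equation}
\varepsilon\ge\frac{c}{\sqrt n}\Big(\frac{|\av{S_z}|}{n}\Big)^{5/2}.
\label{eq:S}
\end{equation}
Every joint eigenspace of $H$, $S$ and $L$ contains a vector with $S_z=S$. Applying~\eqref{eq:L} and~\eqref{eq:S} to this vector gives~\eqref{eq:main}. The statement on ground states follows, since their energy is at most $E_\Omega$. To complete the argument, we give the

\begin{proof}[Proof of Lemma~\ref{lem:caps}]
\emph{Step 1. A formula for the coefficients.} For integers $J,\mu$ and for $0\le J<n$, respectively, we define
$$\alpha_J(\mu)=b_{(J+\mu)/2}\,b_{(J-\mu)/2},\qquad\qquad \beta_J=\frac{b_i}{(2n-1-2i)\,b_{n-1-i}}\quad\text{with } i=\Big\lfloor\frac{n-J}2\Big\rfloor .$$
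Then $\beta_J\asymp(n(n-J))^{-1/2}$ and
\begin{equation}
\beta_{J+1}=\beta_J\quad(J\text{ symmetric}),\qquad \big(n^2-(J+1)^2\big)\beta_{J+1}=(n^2-J^2)\beta_J\quad(J\text{ antisymmetric}).
\label{eq:beta}
\end{equation}
To any sequence $U$ we associate $\theta_0=0$, $\theta_J=J(U_J-U_{J-1})$ and, for $0\le J\le n-2$,
$$W_J=\frac{\theta_{J+1}-\theta_J}{2J+1},\qquad y_J=\frac2{2J+1}\Big(\frac{\theta_{J+1}}{\beta_{J+1}}-\frac{\theta_J}{\beta_J}\Big),\qquad z_J=y_J-y_{J-2},$$
with $y_J=0$ for $J<0$. Clearly $U$ is determined by $U_0$ and the $y_J$. We show in Appendix~\ref{app:caps} that
\begin{equation}
y_J[U^p]=\alpha_J(n-p)\qquad(2\le p\le n).
\label{eq:yU}
\end{equation}
Moreover $U_0^p=0$, because the vector with $J=0$ only involves the $|k,k'\rangle$ with $k+k'=n-1$. Therefore $U=U_0+\sum_ph_pU^p$ is equivalent to the triangular system $y_J=\sum_{\mu\ge0}h_{n-\mu}\,\alpha_J(\mu)$.

To solve it we use two mutually inverse expansions involving the Legendre polynomials,
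$$P_J(\cos\phi)=\sum_{\mu\in\mathbb Z}\alpha_J(\mu)\cos\mu\phi,\qquad
\cos\mu\phi=\sum_{\substack{0\le J\le\mu\\ \mu-J\text{ even}}}\frac{\Gamma_{\mu J}}2\,(P_J-P_{J-2})(\cos\phi),\qquad \Gamma_{\mu J}=\frac{2\mu\,b_{(\mu-J)/2}}{(\mu+J)\,b_{(\mu+J)/2}},$$
where $\mu\ge1$ in the second one and $P_{-1}=P_{-2}=0$. The first is classical. The second holds at $\phi=0$, and its derivative in $\cos\phi$ is Gegenbauer's expansion of $\mu\sin\mu\phi/\sin\phi$ in Legendre polynomials~\cite[Sec.~7.1]{AAR}, since $P_J'-P_{J-2}'=(2J-1)P_{J-1}$. With $\Gamma_{00}=1$, the solution is thus
\begin{equation}
h_{n-\mu}=\sum_{\substack{0\le J\le\mu\\ \mu-J\text{ even}}}\Gamma_{\mu J}\,z_J,\qquad\text{where}\qquad\Gamma_{\mu J}\ge\max\Big\{1,\ c\sqrt{\frac{\mu}{\mu-J+1}}\Big\}.
\label{eq:inverse}
\end{equation}

We also need to know how $z$ depends on $W$. Let $\kappa_J=0$ for symmetric $J$ and $\kappa_J=1/((n^2-J^2)\beta_J)$ for antisymmetric $J$. By~\eqref{eq:beta} we have $\kappa_J\ge\kappa_{J-2}$ and
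\begin{equation}
y_J=\frac{2W_J}{\beta_{J+1}}-2\kappa_J\theta_J,\qquad \theta_J=\sum_{J'<J}(2J'+1)W_{J'} .
\label{eq:yW}
\end{equation}
Consequently, there are coefficients $M_{JJ'}\ge0$, independent of $U$, such that
\begin{equation}
z_J=\frac{2W_J}{\beta_{J+1}}-\sum_{J'<J}M_{JJ'}W_{J'} .
\label{eq:zW}
\end{equation}

\medskip\noindent
\emph{Step 2. The full Coulomb interaction.} In the rest of the proof, $\theta,W,y,z$ refer to $V$, and $W^t,y^t,z^t$ refer to $V^t$. From~\eqref{eq:V} we get
$$\theta_J=\frac{J^2\,V_J}{(n-J)(n+J-\frac12)},\qquad \theta_{J+1}=\frac{(J+1)^2\,V_J}{(n-J-\frac32)(n+J+1)} .$$
In particular $V_J$ is increasing. With $D_J=(n-1)^2-(J+\frac12)^2>0$, this gives
\begin{equation}
W_J=\frac{2n^2-n+J(J+1)}{2(n-J)(n+J+1)D_J}\,V_J,\qquad
y_J=\begin{cases}2W_J/\beta_J&(J\text{ symmetric}),\\[4pt]
\kappa_JV_J\Big(2+\dfrac{n-\frac12+J(J+1)}{D_J}\Big)&(J\text{ antisymmetric}).\end{cases}
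\label{eq:Coulomb}
\end{equation}
In the antisymmetric case, all three factors increase when $J$ is replaced by $J+2$. In the symmetric case, the product $(n-J)(n+J+1)\beta_J$ is multiplied by
$$\frac{(n-J-1)(n+J+3)}{(n-J)(n+J+2)}<1,$$
and the remaining factors of $y_J$ increase. Hence $z_J\ge0$ for all $J$. Since $V_J\asymp(n-J)^{-1/2}$ and $D_J\asymp n(n-J)$, we also read from~\eqref{eq:Coulomb} that
\begin{equation}
W_J\asymp(n-J)^{-5/2},\qquad y_J\asymp\sqrt n\,(n-J)^{-2}\qquad(0\le J\le n-2).
\label{eq:size}
\end{equation}

\medskip\noindent
\emph{Step 3. The cut-off preserves positivity.} The sequence $V^t$ is given by~\eqref{eq:nu}, with the decreasing function $\nu(\sigma)$ replaced by $\nu^t(\sigma)=\min\{\nu(\sigma),\nu(t)\}$. Thus $W_J=\int_0^\infty w_J\,\nu$ and $W_J^t=\int_0^\infty w_J\,\nu^t$, where
$$w_J(\sigma)=\frac{2\sinh(\sigma/2)}{2J+1}\Big[u\sinh(u\sigma)\Big]_{u=J}^{u=J+1}
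=\frac{2\sinh(\sigma/2)}{2J+1}\sum_{i\ge1}\frac{2i\,\sigma^{2i-1}}{(2i-1)!}\int_J^{J+1}u^{2i-1}\rd u .$$
We use twice Chebyshev's inequality, which says that two non-decreasing functions of one variable are positively correlated. The quotient $\int_{J+1}^{J+2}u^{2i-1}\rd u\big/\int_J^{J+1}u^{2i-1}\rd u$ increases with $i$, hence $w_{J+1}/w_J$ is non-decreasing in $\sigma$. Since $\nu^t/\nu$ is also non-decreasing, the ratio $\varrho_J=W_J^t/W_J\in[0,1]$ is non-decreasing in $J$. The signs in~\eqref{eq:zW} now give
\begin{equation}
z_J^t\ge\varrho_J\,z_J\ge0,
\label{eq:zt}
\end{equation}
and $h_p^t\ge0$ follows from~\eqref{eq:inverse}.

\medskip\noindent
\emph{Step 4. The size of the coefficients.} We have $w_J(\sigma)\le\sigma^2e^{(J+3/2)\sigma}$, and $n-J-\frac32\ge(n-J)/4$ for $J\le n-2$. The upper bound on $I$ then gives
\begin{equation}
W_J-W_J^t\le Ct^{5/2},\qquad W_J^t\le C(n-J)^{-5/2}e^{-(n-J)t/8}.
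\label{eq:Wt}
\end{equation}
By~\eqref{eq:yW}, the second estimate implies $y_J^t\le C\sqrt n\,(n-J)^{-2}e^{-(n-J)t/8}$. If $q\le p<2q$ and $p\le n$, then $\alpha_J(n-p)\ge c/\sqrt{nq}$ for either $J=n-q$ or $J=n-q-1$. All the terms in $y_J^t=\sum_ph_p^t\,\alpha_J(n-p)$ are non-negative, and the second bound in~\eqref{eq:h} follows.

For the first bound, let $\mu=n-p$. By~\eqref{eq:size} there is a universal even integer $B$ such that $y_{\mu-Bp}\le y_\mu/2$. Consider the terms of~\eqref{eq:inverse} with $J>\mu-Bp$. For these we have $\Gamma_{\mu J}\ge c\sqrt{n/p}$, as one sees by treating separately $p\le n/2$ and $p>n/2$. By~\eqref{eq:size} and~\eqref{eq:Wt} we also have $\varrho_J\ge1-C(pt)^{5/2}\ge1/2$, provided that $pt\le\delta$ with $\delta$ small enough. Using~\eqref{eq:zt} and summing the telescopic series, we conclude that
$$h_p^t\ge c\sqrt{n/p}\;(y_\mu-y_{\mu-Bp})\ge c\,n\,p^{-5/2}.$$
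This ends the proof of the lemma, and that of Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Derivation of~\eqref{eq:yU}}\label{app:caps}

Let $|J,\mu\rangle$ be the coupled basis of $\gh\otimes\gh$, and $\mathsf E_J$ the projection on the subspace $J$. We use the standard fact~\cite[Chap.~III]{CondonShortley} that $\ell_{1z}$ changes $J$ by at most one, with diagonal elements $\mu/2$ and
\begin{equation}
\big|\langle J,\mu|\ell_{1z}|J-1,\mu\rangle\big|^2=\frac{(J^2-\mu^2)(n^2-J^2)}{4(4J^2-1)} .
\label{eq:CS}
\end{equation}
We also note that the recursion for $b_i$ implies
\begin{equation}
(J^2-\mu^2)\,\alpha_{J-1}(\mu)=\big((J+1)^2-\mu^2\big)\,\alpha_{J+1}(\mu).
\label{eq:alpha}
\end{equation}

We start with $\pi^k=\{|k\rangle\langle k|\otimes|k\rangle\langle k|\}$, and we set $\mu=n-1-2k$. The number $(2J+1)\pi_J^k=|\langle J,\mu|k,k\rangle|^2$ vanishes unless $J$ is symmetric and $J\ge|\mu|$. Projecting the relation $(\ell_{1z}-\ell_{2z})|k,k\rangle=0$ on an antisymmetric $J$, we obtain from~\eqref{eq:CS}
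\begin{equation}
(J^2-\mu^2)(n^2-J^2)\,\pi_{J-1}^k=\big((J+1)^2-\mu^2\big)\big(n^2-(J+1)^2\big)\,\pi^k_{J+1}.
\label{eq:pirec}
\end{equation}
For the largest $J$ we have $(2n-1)\pi^k_{n-1}=\binom{n-1}{k}^2\big/\binom{2n-2}{2k}=b_kb_{n-1-k}/b_{n-1}$. Together with~\eqref{eq:beta} and~\eqref{eq:alpha}, this gives the known value of these Clebsch-Gordan coefficients,
\begin{equation}
\pi_J^k=\beta_J\,\alpha_J(n-1-2k).
\label{eq:pi}
\end{equation}

Next we claim that, for $0\le\mu\le n$ and $0\le J<n$,
\begin{equation}
\frac{2\,\theta_J[U^{n-\mu}]}{\beta_J}=\eta_J(\mu):=(J^2-\mu^2)\big(\alpha_J(\mu)+\alpha_{J-1}(\mu)\big).
\label{eq:eta}
\end{equation}
This implies~\eqref{eq:yU}, because $\eta_{J+1}(\mu)-\eta_J(\mu)=(2J+1)\alpha_J(\mu)$ by~\eqref{eq:alpha}. Both sides of~\eqref{eq:eta} vanish for $\mu=n$ and $\mu=n-1$.

Consider first $U=U^{2k+1}$ with $k\ge1$, so that $\mu=n-1-2k$. Summing~\eqref{eq:CS} over the magnetic quantum number gives $\sum_a\tr(\mathsf E_J\ell_{1a}\mathsf E_{J-1}\ell_{1a})=J(n^2-J^2)/4$, where $a=x,y,z$. Hence
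\begin{equation}
\sum_a\tr\big(\mathsf E_J[\ell_{1a},[\ell_{1a},U]]\big)=\tfrac12\Big((n^2-J^2)\theta_J-\big(n^2-(J+1)^2\big)\theta_{J+1}\Big).
\label{eq:Lap1}
\end{equation}
Since $U$ commutes with $\bl_1+\bl_2$, one of the $\ell_{1a}$ may be replaced by $-\ell_{2a}$. By rotation invariance, $U$ may then be replaced by $\Pi_k\otimes\Pi_{k+1}$. We have $[\ell_-,\Pi_m]=\sqrt{m(n-m)}\,|m\rangle\langle m-1|$, and therefore the left side of~\eqref{eq:Lap1} equals $\langle k,k|\mathsf E_J\,\ell_{1+}\ell_{2-}|k,k\rangle$. Expanding $(\bl_1+\bl_2)^2$, we see that this number is
\begin{equation}
\frac{2J+1}4\,\big(J^2+(J+1)^2-n^2-\mu^2\big)\,\pi_J^k .
\label{eq:Lap2}
\end{equation}
The equality of~\eqref{eq:Lap1} and~\eqref{eq:Lap2} determines the $\theta_J$ from $\theta_0=0$. Its solution is $\theta_J=\frac12(J^2-\mu^2)(\pi^k_J+\pi^k_{J-1})$, with $\pi^k_{-1}=0$. Indeed, the equation is then a polynomial identity for symmetric $J$, and it reduces to~\eqref{eq:pirec} for antisymmetric $J$. By~\eqref{eq:pi} and~\eqref{eq:beta}, this proves~\eqref{eq:eta} for $U^{2k+1}$.

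The even cases follow by induction from $U^{2k+2}+U^{2k}=2U^{2k+1}+\pi^k$. We only have to check that
$$\eta_J(\mu-1)+\eta_J(\mu+1)=2\eta_J(\mu)+2J\big(\alpha_J(\mu)-\alpha_{J-1}(\mu)\big).$$
When $J-\mu$ is even, the recursion for $b_i$ gives $\eta_J(\mu\pm1)=\eta_{J+1}(\mu\pm1)=(J\mp\mu)(J+1\pm\mu)\,\alpha_J(\mu)$. Both sides of the identity are then equal to $2(J^2+J-\mu^2)\alpha_J(\mu)$, at $J$ as well as at $J+1$. This proves~\eqref{eq:eta}.

\section{Connection between the low-energy states and the classical skyrmion}\label{app:skyrmion}

Here we prove Theorem~\ref{thm:corr}. The idea is that a unit vector field on the sphere with zero mean has a Dirichlet energy at least equal to that of the identity map, with equality only if it is a spherical harmonic of degree one. Theorem~\ref{thm:main} provides the zero mean, and~\eqref{eq:Theta} provides the sharp bound on the Dirichlet energy. Throughout this appendix $\av\cdot$ refers to $\Psi_N$, so that $\varepsilon=o(n^{-1/2})$.

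\subsubsection*{The limiting correlation function}

We define two non-negative measures on $[-1,1]$ by
$$\int f\,\rd\rho_N=\frac1{N^2}\Big\langle\sum_{i\ne i'}f(\omega_i\cdot\omega_{i'})\Big\rangle,\qquad
\int f\,\rd\rho_N'=\frac1{N^2}\Big\langle\sum_{i\ne i'}f(\omega_i\cdot\omega_{i'})(1-4\,\bs_i\cdot\bs_{i'})\Big\rangle .$$
Recall that $\frac14-\bs_i\cdot\bs_{i'}$ is the projection on the spin singlet. Let $\rho$ and $\rho'$ be their weak limits along a subsequence. By the addition theorem, the Legendre moments of $\rho$ and of $\rho-\rho'$ are non-negative, since the missing terms $i=i'$ contribute $O(1/N)$.

The determinant $\Omega$ has a uniform density and a negative exchange energy, so that $E_\Omega\le N^2/(2R)$. Hence $\int(2-2u)^{-1/2}\rd\rho(u)\le1$, and for $0<r<1$
$$\sum_{l\ge0}r^l\int P_l\,\rd\rho=\int\frac{\rd\rho(u)}{\sqrt{1-2ru+r^2}}\le\frac1{\sqrt r}.$$
The term $l=0$ is equal to one. Letting $r\to1$, we find that $\rd\rho=\rd u/2$.

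Let $G_l=(2l+1)\int P_l\,\rd(\rho-\rho')\ge0$. Integrating the inequality $\rho-\rho'\le\rho$ against the Poisson kernel $\sum_l(2l+1)r^lP_l\ge0$, we obtain $\sum_lG_l\le1$. Therefore
$$\rd\rho'=\tfrac12\big(1-G(u)\big)\,\rd u,\qquad G=\sum_{l\ge0}G_lP_l .$$
By~\eqref{eq:main} we have $\av{(S/N)^{5/2}}\to0$, and hence $G_0=\lim4\av{\mathbf S^2}/N^2=0$. We have to show that $G(u)=u$.

\subsubsection*{Doubly occupied orbitals}

The operator $H[\pi^k]=\int(a_k^2+Qa_k)\,\rd\omega$ measures the double occupancy of the $k$th orbital. Since $A_kA_{k+1}\ge0$, we have $a_k^2\le A_k^2+A_{k+1}^2$. Moreover $\int A_m^2\,\rd\omega=T_{2m}+m/n$. For fixed $0<x<1/4$, the bound~\eqref{eq:Theta} thus gives
\begin{equation}
\limsup\ \frac1n\sum_{k<xn}\av{H[\pi^k]}\le x^2+Cx^3 .
\label{eq:upper}
\end{equation}

We now bound the same quantity from below in terms of $G$. It equals $n^{-2}\av{H[\Phi^n]}$ with $\Phi^n=n\sum_{k<xn}\pi^k\ge0$. If $J$ is symmetric and $J/n\to r\in(1-2x,1)$, then~\eqref{eq:pi}, Stirling's formula and Fatou's lemma give
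$$\liminf\Phi^n_J\ge\Phi(r):=\int_{1-2x}^r\frac{\rd\zeta}{\pi\sqrt{(1-r^2)(r^2-\zeta^2)}} .$$
Let $\varphi\ge0$ be continuous with compact support in $(1-2x,1)$, and such that $\varphi<\Phi$ on this interval. Then $\Phi_J^n\ge\varphi(J/n)$ for all symmetric $J$, when $n$ is large. By the Pauli principle, a pair has a symmetric $J$ exactly when it is a spin singlet. Therefore
\begin{equation}
H[\Phi^n]\ge\sum_{i\ne i'}\varphi(J_{ii'}/n)\,\big(\tfrac14-\bs_i\cdot\bs_{i'}\big).
\label{eq:singlet}
\end{equation}

To return to the position variables, we recall that $\mathcal P\omega\mathcal P=\pm\bl/(j+1)$ for one electron. It follows that $\sum_a\mathcal P\omega_a(1-\mathcal P)\omega_a\mathcal P=\mathcal P/(j+1)$, so that $\|[\omega_a,\mathcal P]\|\to0$. We also have $\bl_1\cdot\bl_2/(j+1)^2=2(J/n)^2-1+O(1/n)$. Hence
$$\big\|\mathcal Pf(\omega_1\cdot\omega_2)\mathcal P-f\big(2(J/n)^2-1\big)\big\|\to0\qquad\text{on }\gh\otimes\gh,$$
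first for polynomials and then for every continuous $f$. We take the limit in~\eqref{eq:singlet}, and let $\varphi$ increase to $\Phi$. With $u=2r^2-1$, this gives
\begin{align}
\liminf\ \frac1n\sum_{k<xn}\av{H[\pi^k]}
&\ge\frac14\int_{1-2x}^1\rd\zeta\int_{r=\zeta}^1\frac{\big(1-G(2r^2-1)\big)\,\rd(r^2)}{\pi\sqrt{(1-r^2)(r^2-\zeta^2)}}\nonumber\\
&=\frac14\int_{1-2x}^1\Big(1-\sum_lG_l\,P_l(\zeta)^2\Big)\,\rd\zeta .
\label{eq:lower}
\end{align}
For the last equality we have substituted $2r^2-1=\zeta^2+(1-\zeta^2)\cos\phi$ and used the product formula for $P_l$.

The integrand in~\eqref{eq:lower} is the sum of the non-negative terms $1-\sum_lG_l$ and $G_l(1-P_l^2)$. For each $l$ we have $1-P_l(\zeta)^2=l(l+1)(1-\zeta)+O((1-\zeta)^2)$. We compare with~\eqref{eq:upper}, divide by $x^2$ and let $x\to0$. By Fatou's lemma,
$$\sum_lG_l=1,\qquad\sum_l\frac{l(l+1)}2\,G_l\le1 .$$
Since $G_0=0$, the only possibility is $G_1=1$. Thus $\rd(\rho-\rho')=u\,\rd u/2$ for every convergent subsequence, which is~\eqref{eq:corr}. \qed

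\end{document}
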